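# Deterministic quasi-polynomial counting of contingency tables with arbitrary margins

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barvinok, Luria, Samorodnitsky and Yong gave a randomized algorithm that approximates the number of contingency tables with *smooth* margins and total $N$, within relative error $\varepsilon$, in time $\varepsilon^{-O(1)}N^{O(\log N)}$. We obtain this running time deterministically and for all margins. Our algorithm is also quasi-polynomial when the margins are given in binary, and it approximates the volume of every transportation polytope.

## 1. Introduction

Let $m,n\ge2$, and let $r=(r_1,\dots,r_m)$ and $c=(c_1,\dots,c_n)$ be positive integer vectors with common sum $N$. Write $Z(r,c)$ for the number of nonnegative integer matrices with row sums $r$ and column sums $c$.

### Previous results

Barvinok, Luria, Samorodnitsky and Yong [BLSY] approximate $Z(r,c)$ within relative error $\varepsilon$ in randomized time $\varepsilon^{-O(1)}N^{O(\log N)}$. They require $\varepsilon\gg2^{-m}+2^{-n}$ and smooth margins. In particular, all entries of the typical table must be $O(N/mn)$.

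The randomized problem was settled in 2026. The preprint [O] gives a fully polynomial randomized approximation scheme for arbitrary margins in binary. Chen and Liu [CL, Corollary C.21] give one for unary data.

The best deterministic results are much weaker (see also the survey in [LM, §1]).

- For a fixed number of rows there is a fully polynomial approximation scheme [GKM+].
- For general margins, convex programs give estimates within factors exponential in $m+n$, such as $N^{O(m+n)}$ [B09, BLP, LM].
- Asymptotic formulas cover sparse, constant, and dense smooth margins [GM, CM, BH].

To my knowledge, no deterministic subexponential-time algorithm was known that approximates $Z(r,c)$ for all margins, even within a factor of 2.

### New results

**Theorem 1.** There is a deterministic algorithm that, given arbitrary margins $r,c$ and $0<\varepsilon<1$, computes $Z(r,c)$ within relative error $\varepsilon$ using
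$$
M^{O(\log M)}\,(\varepsilon^{-1}\log N)^{O(1)}\quad\text{bit operations},\qquad M=\min\{N,\ mn/\varepsilon\}.
$$

The bound $M\le N$ gives the running time of [BLSY] without smoothness, randomness, or a restriction on $\varepsilon$. The bound $M\le mn/\varepsilon$ makes the dependence on $\log N$ polynomial. The advance over [O, CL] is determinism. Those randomized algorithms run in polynomial time, and we do not obtain a deterministic polynomial bound.

**Corollary 2.** The volume of any $m\times n$ transportation polytope with positive integer margins can be computed deterministically within relative error $\varepsilon$ in time $(mn/\varepsilon)^{O(\log(mn/\varepsilon))}(\log N)^{O(1)}$.

The proof has two ingredients.

1. Up to explicit one-variable factors, $Z$ is within a factor $n^{O(\log n)}$ of a log-concave function of the margins (Theorem 6). More precisely, the log-concave integral of [BLSY] approximates $Z$ within this factor for *all* margins, independently of $N$.
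2. Sums over tables with *soft* row and column constraints can be computed deterministically in quasi-polynomial time (Theorem 10).

The first ingredient shows that, after a suitable exponential tilt, the desired tables carry a quasi-polynomial fraction of the soft sum. The second lets us find the tilt and extract that fraction.

Several ideas come from earlier work. The integral representation and the use of Prékopa's theorem are Barvinok's [B07, B08]. The entropy argument is in the style of [R, AR]. Independent geometric entries and Fourier inversion are used in [BH]. Section 4 draws on low-rank methods [B05], multipole expansions [GR] and Taylor interpolation [B16], but needs no zero-free region. Relaxing constraints and then optimizing external fields is also the strategy of the randomized algorithm in [CL].

### Notation

A *line* is a row or a column, and $V$ is the set of lines. A *margin vector* is a vector $b=(r,c)\in\mathbb R_{\ge0}^V$ with $\sum r_i=\sum c_j$. Let $\mathcal P(b)$ be its transportation polytope, $\mathcal T(b)$ the set of integer points of $\mathcal P(b)$, and $Z(b)=|\mathcal T(b)|$. These sets are empty if $b$ has a negative coordinate.

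Let $e_{ij}$ be the margin vector of the matrix unit $E_{ij}$. Then $Z(b-ke_{ij})$ counts the tables $D=(d_{ij})\in\mathcal T(b)$ with $d_{ij}\ge k$. In particular, $Z(b)\le Z(b+e_{ij})$.

For integers $s\ge0$ put $\kappa(s)=s^se^{-s}/s!$. This sequence decreases from $\kappa(0)=1$, and
$$
\kappa(s)\asymp(s+1)^{-1/2},\qquad \log\frac{\kappa(s)}{\kappa(s+1)}\le\frac1{2s}\quad(s\ge1).
$$
All implied constants, and all constants called $C$, are absolute.

## 2. Three elementary lemmas

The first lemma is the classical bracketing injection [GK].

**Lemma 3.** Suppose $c_j>c_k$, and obtain $b'$ from $b$ by lowering $c_j$ and raising $c_k$ by one. There is an injection $\mathcal T(b)\to\mathcal T(b')$ of the form $D\mapsto D-E_{lj}+E_{lk}$, where $l$ depends on $D$.

*Proof.* For $l=1,\dots,m$ in turn, write $d_{lj}$ closing brackets followed by $d_{lk}$ opening brackets. Match brackets as usual. The unmatched ones read $)\cdots)(\cdots($, with at least one closing bracket.

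Reverse the last unmatched closing bracket. It is the last closing bracket of its row, because a closing bracket directly after it would also be unmatched. So the new word encodes a table of the stated form. The matched pairs are unchanged, and the reversed bracket is now the first unmatched opening bracket. Hence $D$ can be recovered. ∎

**Lemma 4.** Suppose $c_n$ is a smallest column sum and $D$ is uniform in $\mathcal T(b)$. Then
$$
\mathbb E\,d_{in}\le r_i/n,\qquad \Pr\bigl(r_i-d_{in}+1\le x(r_i+1)\bigr)\le2x\quad(x>0).
$$

*Proof.* By Lemma 3, $Z$ is a symmetric unimodal function of how a fixed total is split between two columns. For $j<n$ and $0\le a\le k$ we have $c_n-k\le\min(c_j-a,\ c_n-k+a)$. Therefore
$$
\Pr(d_{in}\ge k)\le\Pr(d_{ij}\ge a,\ d_{in}\ge k-a).
$$
Taking $a=k$ gives $\mathbb E d_{in}\le\mathbb E d_{ij}$, and hence the first claim.

Next take $k=r_i-t$ and sum over $a$. At most $t+1$ of the events on the right hold at once, so $(k+1)\Pr(d_{in}\ge k)\le t+1$. Thus $(r_i+2)\Pr(r_i-d_{in}\le t)\le2(t+1)$, which gives the second claim. ∎

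**Lemma 5.** If $r_i,c_j\ge1$, then
$$
0\le1-\frac{Z(b-e_{ij})}{Z(b)}\le mn\max\Bigl(\frac n{r_i},\frac m{c_j}\Bigr).
$$

*Proof.* The middle expression is the fraction of tables with $d_{ij}=0$. For each such table choose $i',j'$ with $d_{ij'}\ge r_i/n$ and $d_{i'j}\ge c_j/m$. For $1\le t\le\lceil\min(r_i/n,c_j/m)\rceil$, add $t(E_{ij}+E_{i'j'}-E_{ij'}-E_{i'j})$. The resulting table and the pair $(i',j')$ determine both $t$ and the original table. ∎

## 3. Approximate log-concavity for all margins

For a positive matrix $X$, write $|X|=\sum x_{ij}$. For a margin vector $b$ with total $N$, define
$$
\Gamma_X(b)=\max_{Y\in\mathcal P(b)}\prod_{ij}\Bigl(\frac{e\,x_{ij}}{y_{ij}}\Bigr)^{y_{ij}},\qquad
\Phi(b)=\int_{X>0}e^{-|X|}\,\Gamma_X(b)\,dX .
$$
Factors with $y_{ij}=0$ equal 1. The integral is finite because $\Gamma_X(b)\le(e|X|/N)^N$. For integer $b$ put
$$
\Psi(b)=\Phi(b)\,\frac{\prod_{v\in V}\kappa(b_v)}{\kappa(N)}.
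$$

**Theorem 6.** The function $\Phi$ is log-concave, and every integer margin vector satisfies
$$
\Psi(b)\le Z(b)\le e^{C\log^2n}\,\Psi(b).
$$

By transposition, $n$ may be replaced by $\min(m,n)$. The quantity $\Psi(b)$ is the integral $\int_\Delta\phi$ of [BLSY]. The new statement is the upper bound. In [BLSY] the ratio $Z/\Psi$ is bounded by $N^{O(\log N)}$ for smooth margins and by $N^{O(\min(m,n))}$ in general.

### 3.1. Log-concavity and the lower bound

The function $y\log(x/y)+y-x$ is jointly concave, nonpositive, and homogeneous of degree one. Hence $\log\Gamma_X(b)-|X|$ has the same three properties as a function of $(X,b)$. Marginals of log-concave functions are log-concave [P], so $\Phi$ is log-concave.

Deleting a line with margin zero changes neither $Z$ nor $\Psi$, so assume $b>0$. Put
$$
w_X(D)=\prod_{ij}\frac{x_{ij}^{d_{ij}}}{d_{ij}!},\qquad Z_X(b)=\sum_{D\in\mathcal T(b)}w_X(D),\qquad
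p(X)=\frac{Z_X(b)\,\kappa(N)}{\Gamma_X(b)\prod_v\kappa(b_v)}.
$$
Then $Z(b)=\int e^{-|X|}Z_X(b)\,dX$.

The maximizer $Y$ defining $\Gamma_X(b)$ is the matrix in $\mathcal P(b)$ obtained by scaling the rows and columns of $X$ [BLSY, Theorem 8.1]. Thus $Z_X(b)=e^{-N}\Gamma_X(b)Z_Y(b)$. Let $B$ be the doubly stochastic $N\times N$ matrix with $r_i\times c_j$ blocks filled with $y_{ij}/(r_ic_j)$. Expanding the permanent gives $\operatorname{per}B=e^{-2N}Z_Y(b)/\prod_v\kappa(b_v)$. Therefore
$$
p(X)=\frac{N^N}{N!}\operatorname{per}B\ge1
$$
by the van der Waerden inequality of Egorychev and Falikman. This proves $\Psi\le Z$.

### 3.2. An entropy bound

**Lemma 7.** Let independent Bernoulli variables have means $\nu_a<1$ whose sum is an integer $c\ge1$. Let $\beta$ be the probability that their sum equals $c$. Then
$$
\log\frac{\beta}{\kappa(c)}\le\frac Cc\sum_a\nu_a\log\frac1{1-\nu_a}.
$$

*Proof.* Put $u=c^{-1}\sum\nu_a^2$ and $z=e^{\mathrm i\theta}-1$, where $|\theta|\le\pi$. Both $|1+\nu z|$ and $|e^{\nu z}|$ are at most $\exp(-\nu(1-\nu)|z|^2/2)$. Also $|e^{\nu z}-1-\nu z|\le\nu^2|z|^2/2$, since $\operatorname{Re}z\le0$. Telescoping gives
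$$
\Bigl|\prod_a(1+\nu_az)-e^{cz}\Bigr|\le cu\,|z|^2e^{-c(1-u)|z|^2/2}.
$$
Now $|z|\asymp|\theta|$, and $\kappa(c)$ is the probability that a Poisson variable of mean $c$ equals $c$. For $u\le1/2$, Fourier inversion therefore gives $\beta/\kappa(c)\le1+Cu$. For $u>1/2$, integrating the bound on $\prod|1+\nu_az|$ gives $\beta/\kappa(c)\le C(1-u)^{-1/2}$.

In both cases $\log(\beta/\kappa(c))\le C\log\frac1{1-u}$. Apply Jensen's inequality with weights $\nu_a/c$. ∎

Order the columns so that $c_1\ge\dots\ge c_n$, and give row $i$ a set of $r_i$ labelled tokens. An *assignment* $\sigma$ sends tokens to columns, with exactly $c_j$ tokens sent to column $j$. Give the pair $(X,\sigma)$ the density proportional to
$$
e^{-|X|}\prod_a x_{\operatorname{row}(a),\sigma(a)}.\tag{1}
$$
The sum of the products over $\sigma$ is $Z_X(b)\prod r_i!$. So $X$ has density $e^{-|X|}Z_X(b)/Z(b)$, and
$$
\Psi(b)/Z(b)=\mathbb E[1/p(X)]\ge\exp(-\mathbb E\log p(X)).\tag{2}
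$$

Let $A_j=\sigma^{-1}(j)$ and $\nu_{aj}=\Pr(a\in A_j\mid X,A_{j+1},\dots,A_n)$. Let $\beta_j$ be the probability that independent Bernoulli variables with means $(\nu_{aj})_a$ sum to $c_j$.

Condition on $X$ for the moment, and write $H$ for entropy and $h$ for binary entropy. Compare the law of $A_j$, given $A_{j+1},\dots,A_n$, with the Bernoulli product law conditioned on size $c_j$. Gibbs' inequality bounds its entropy by $\sum_ah(\nu_{aj})+\log\beta_j$.

Since conditioning reduces entropy, the chain rule for the indicators of $\sigma(a)=n,n-1,\dots,1$ gives $\sum_j\mathbb E\,h(\nu_{aj})\le H(\sigma(a))$. With $y_{ij}=\mathbb E[d_{ij}\mid X]$, where $D$ is the table of $\sigma$, we obtain
$$
H(\sigma)\le\sum_{ij}y_{ij}\log\frac{r_i}{y_{ij}}+\sum_j\mathbb E[\log\beta_j\mid X].
$$
On the other hand, $\log(Z_X(b)\prod r_i!)=H(\sigma)+\sum y_{ij}\log x_{ij}$. As $(y_{ij})\in\mathcal P(b)$, it follows that
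$$
\log Z_X(b)\le\log\Gamma_X(b)+\sum_i\log\kappa(r_i)+\sum_j\mathbb E[\log\beta_j\mid X].
$$
Use $\beta_1\le1$, $\kappa(N)\le\kappa(c_1)$ and Lemma 7, and average over $X$. This gives
$$
\mathbb E\log p(X)\le C\sum_{j=2}^n\frac1{c_j}\,\mathbb E\sum_a\nu_{aj}\log\frac1{1-\nu_{aj}}.\tag{3}
$$

Given $A_{j+1},\dots,A_n$, the remaining tokens and the first $j$ columns of $X$ again have a law of the form (1), independent of the other columns of $X$. Column $j$ is a smallest column of that instance. The next lemma therefore bounds the $j$th term of (3) by $C(\log j)/j$. Together with (2), this proves Theorem 6.

### 3.3. The smallest column

**Lemma 8.** Suppose $n\ge2$ and $c_n\ge1$ is a smallest column sum. Under (1), the probabilities $\nu_a=\Pr(\sigma(a)=n\mid X)$ satisfy
$$
\Delta:=\frac1{c_n}\,\mathbb E\sum_a\nu_a\log\frac1{1-\nu_a}\le\frac{C\log n}{n}.
$$

*Proof.* **Step 1: reduction to single tables.** Put $J(s,t)=s\log(1+s/t)$. This function is convex and homogeneous of degree one, hence subadditive. It decreases in $t$. Since $\mathbb E[d_{ij}\mid X]=x_{ij}Z_X(b-e_{ij})/Z_X(b)$,
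$$
c_nZ(b)\,\Delta=\sum_{i:\,r_i>0}\int e^{-|X|}J\Bigl(x_{in}Z_X(b-e_{in}),\ \sum_{j<n}x_{ij}Z_X(b-e_{ij})\Bigr)dX .
$$
For each $i$ and each $j<n$, Lemma 3 gives an injection $\iota_j:\mathcal T(b-e_{in})\to\mathcal T(b-e_{ij})$. So the value of $J$ above is at most
$$
\sum_{D'\in\mathcal T(b-e_{in})}x_{in}w_X(D')\log\Bigl(1+\frac1{\sum_{j<n}R_j}\Bigr),\qquad
R_j=\frac{x_{ij}\,w_X(\iota_jD')}{x_{in}\,w_X(D')}.
$$
Write $D=D'+E_{in}$, so that $x_{in}w_X(D')=d_{in}w_X(D)$. The function $e^{-|X|}w_X(D)$ is the density of independent Gamma variables with shapes $d_{lj}+1$. Consequently
$$
\Delta\le\mathbb E\log\Bigl(1+\frac1{\sum_{j<n}R_j}\Bigr)\tag{4}
$$
in the following experiment. Choose $(D,i,k)$ uniformly from the $c_nZ(b)$ triples with $D\in\mathcal T(b)$ and $1\le k\le d_{in}$. Then choose $X$ from that Gamma law.

Put $\xi_{lj}=x_{lj}/(d_{lj}+1)$, and let $l_j$ be the row changed by $\iota_j$. Then $d_{l_jj}\ge1$, and we claim
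$$
R_j\ge\frac{d_{ij}+1}{4d_{in}}\,\rho_j,\qquad \rho_j=\frac{\xi_{ij}\,\xi_{l_jn}}{\xi_{in}\,\xi_{l_jj}}.
$$
If $l_j=l\ne i$, this follows from $R_j=\frac{x_{ij}}{x_{in}}\frac{x_{ln}}{d_{ln}+1}\frac{d_{lj}}{x_{lj}}$. If $l_j=i$, then $R_j=d_{ij}/d_{in}$ and $\rho_j=1$.

Define
$$
T=\frac{d_{in}}{r_i-d_{in}+n-1},\qquad \lambda_j=\frac{d_{ij}+1}{r_i-d_{in}+n-1},\qquad \zeta=\prod_{j<n}\rho_j^{-\lambda_j}.
$$
Since $\sum_{j<n}\lambda_j=1$, the weighted AM–GM inequality and (4) give
$$
\Delta\le\mathbb E\log(1+4T\zeta).\tag{5}
$$

**Step 2: a moment of $\zeta$.** Let $\gamma=1-1/\log_2(2n)\in[1/2,1)$, and condition on $(D,i,k)$. A variable $\xi$ attached to an entry $d$ has mean one. If $d\ge1$, then $\mathbb E\xi^{-1}\le2$. If $d=0$, then $\mathbb E\xi^{-1/2}=\sqrt\pi$ and $\mathbb E\xi^{-\gamma}\le(1-\gamma)^{-1}$. For $0\le s\le\gamma$, Jensen's inequality therefore gives
$$
\mathbb E\xi^s\le1,\qquad \mathbb E\xi^{-s}\le(1-\gamma)^{-s/\gamma},\qquad
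\mathbb E\xi^{-s}\le\pi^s\ \text{ if }d\ge1\text{ or }s\le\tfrac12 .
$$

Only indices $j$ with $l_j\ne i$ contribute to $\zeta^\gamma$. They involve four disjoint families of cells, and in each family the absolute values of the exponents sum to at most $\gamma$.

- The cell $(i,n)$ and the cells $(l_j,j)$ have positive exponents. They contribute at most 1 to the expectation.
- The cells $(i,j)$ contribute at most $\pi$, because $d_{ij}=0$ implies $\gamma\lambda_j\le\gamma/(n-1)\le1/2$.
- The cells $(l_j,n)$, after merging repetitions, contribute at most $(1-\gamma)^{-1}$.

Hence
$$
\mathbb E[\zeta^\gamma\mid D,i,k]\le\pi\log_2(2n).\tag{6}
$$

**Step 3: the size of $T$.** Given $(i,k)$, the table $D-kE_{in}$ is uniform in $\mathcal T(b-ke_{in})$, so Lemma 4 applies to it. Given $(D,i)$, the mean of $d_{in}-k$ is $(d_{in}-1)/2$. Therefore $\mathbb E[d_{in}\mid i]\le1+2(r_i-1)/n$. Since $\min(T,1)\le2d_{in}/(r_i+n-1)$, we get
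$$
\mathbb E\min(T,1)\le4/n.\tag{7}
$$

If $T>x\ge1$, then one of the ratios
$$
\frac{r_i}{r_i-k+1},\qquad\frac{r_i-k+1}{r_i-d_{in}+1}
$$
exceeds $\sqrt x$. Given $i$, the law of $k$ is nonincreasing on $\{1,\dots,r_i\}$, so the first event has probability at most $x^{-1/2}$. By Lemma 4, the second has probability at most $2x^{-1/2}$. Thus
$$
\mathbb E\log^+T\le\int_1^\infty\min\Bigl(\frac4n,\frac3{\sqrt x}\Bigr)\frac{dx}x\le\frac{C\log n}n.\tag{8}
$$

Finally,
$$
\log(1+4T\zeta)\le\log^+T+\gamma^{-1}\bigl(4\min(T,1)\,\zeta\bigr)^\gamma .
$$
Combine (5)–(8), using Jensen's inequality and $n^{-\gamma}\le2/n$. ∎

### 3.4. A supporting hyperplane

**Lemma 9.** For every positive integer margin vector $b$ there is $a\in\mathbb R_{\ge0}^V$ with $a\cdot b\le mn$ such that $\Phi(b')\le\Phi(b)e^{a\cdot(b'-b)}$ for all margin vectors $b'$.

*Proof.* Take a supergradient $a$ of $\log\Phi$ at $b$. By Theorem 6, $\Phi(b+ke_{ij})\ge e^{-C\log^2n}\kappa(N+k)$, which does not decay exponentially in $k$. Hence $a\cdot e_{ij}\ge0$ for all $i,j$.

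We may add a constant to the row coordinates of $a$ and subtract it from the column coordinates. Making the least row coordinate zero gives $a\ge0$.

By the homogeneity and nonpositivity noted in §3.1, $\Phi(sb)\ge s^{mn}\Phi(b)$ for $0<s<1$. Letting $s\to1$ gives $a\cdot b\le mn$. ∎

## 4. Computing with soft constraints

Write $\mathbf e(\theta)=e^{2\pi\mathrm i\theta}$, and let $\|\theta\|$ be the distance from $\theta$ to $\mathbb Z$.

Fix an integer $P\ge\max(m,n)$ and positive rationals $\alpha_v$ for $v\in V$. For a row $i$ and a column $j$, put $\gamma_{ij}=\alpha_i+\alpha_j$. Let the entries $d_{ij}$ be independent, with
$$
\Pr(d_{ij}=k)=(1-e^{-\gamma_{ij}})e^{-k\gamma_{ij}}\qquad(k\ge0).
$$
Let $S_v$ be the sum of the entries in line $v$. Each line has a weight function
$$
f_v(s)=\sum_{\theta\in\Theta_v}\mu_v(\theta)\,\mathbf e(\theta s),\qquad
\Theta_v\subset\mathbb Q,\quad|\Theta_v|\le P,\quad\sum_\theta|\mu_v(\theta)|\le2 .
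$$
Each coefficient is given in the form $x\,\mathbf e(y)$ with $x,y\in\mathbb Q$. Let $\mathcal L$ be the total input length, and put
$$
A=\mathbb E\prod_v\max\bigl(|f_v(S_v)|,\,1/P\bigr)\ \ge\ P^{-2P}.
$$

**Theorem 10.** For $2^{-P}\le\tau<1$, one can compute $\mathbb E\prod_vf_v(S_v)$ within additive error $\tau A$, deterministically, in $P^{O(\log P)}(\mathcal L/\tau)^{O(1)}$ bit operations.

*Proof.* Call the elements of $\Theta_v$ the *phases* of $v$. Expanding the weights, the desired value is
$$
\sum_{(\theta_v)}\ \prod_v\mu_v(\theta_v)\prod_{ij}K_{ij}(\theta_i+\theta_j),\qquad
K_{ij}(\theta)=\frac{1-e^{-\gamma_{ij}}}{1-e^{-\gamma_{ij}}\mathbf e(\theta)}.\tag{9}
$$
We have $|K_{ij}(\theta)|^{-2}=1+\sin^2(\pi\theta)/\sinh^2(\gamma_{ij}/2)$. Hence $|K_{ij}|\le1$ always, and $|K_{ij}(\theta)|\le1/2$ when $\|\theta\|>\gamma_{ij}$.

Put $\delta=P^{-8}$ and $L=2\lceil\log_2(1/\delta)\rceil$. If $\min(m,n)\le L$, enumerate the phases on the shorter side. The remaining sum factorizes, and we are done. So assume $m,n>L$.

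**Step 1: anchors and good phases.** The *anchors* are the $L$ rows and the $L$ columns with the smallest values of $\alpha$. Call all other lines *ordinary*.

Add a constant to the row values of $\alpha$ and subtract it from the column values, so that the largest anchor value is the same on both sides. This leaves every $\gamma_{ij}$ unchanged. Now each ordinary line $v$ has $\alpha_v>0$, and $\gamma_{vw}\le2\alpha_v$ for every anchor $w$ on the opposite side.

Fix the anchor phases. A phase $\theta$ of an ordinary line $v$ is *good* if $\|\theta+\theta_w\|\le2\alpha_v$ for more than $L/2$ opposite anchors $w$. Otherwise it is *bad*, and then
$$
\prod_{w\text{ an opposite anchor}}|K_{vw}(\theta+\theta_w)|\le2^{-L/2}\le\delta.\tag{10}
$$

If $\theta,\theta'$ are good phases of lines $v,v'$ on the same side, some anchor serves both. So $\|\theta-\theta'\|\le2\alpha_v+2\alpha_{v'}$.

On each side, take a line of least $\alpha$ among those having a good phase, and call one of its good phases the *centre* of that side. Use $0$ if there is no such line. Modulo 1, every good phase of $v$ equals the centre of its side plus a number $t$ with $|t|\le4\alpha_v$. To this phase associate
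$$
z_v=\alpha_v-2\pi\mathrm it,\qquad\text{so that}\quad|\operatorname{Im}z_v|\le26\alpha_v .
$$
The sets of good phases and the two centres depend only on the anchor phases.

**Step 2: low-degree approximation.** Let $\omega$ be the sum of the two centres. For $\operatorname{Re}z>0$ put
$$
\Lambda(z)=-\log\bigl(1-\mathbf e(\omega)e^{-z}\bigr),\qquad\text{so that}\quad|\Lambda'(z)|\le1/\operatorname{Re}z .
$$
For opposite ordinary lines $u,v$ with good phases,
$$
K_{uv}(\theta_u+\theta_v)=K_{uv}(\omega)\,e^{\Lambda(z_u+z_v)-\Lambda(\gamma_{uv})},\qquad
|\Lambda(z_u+z_v)-\Lambda(\gamma_{uv})|\le26.\tag{11}
$$

Order all ordinary lines by nondecreasing $\alpha$. For a good phase $\theta$ of $v$, let $\Lambda_{v,\theta}$ be the degree-$q$ Taylor polynomial of $z\mapsto\Lambda(z+z_v)$ at the point $2000\alpha_v$.

On the disc of radius $2000.5\,\alpha_v$ about this point we have $\operatorname{Re}(z+z_v)\ge\alpha_v/2$. So the function differs from its central value by at most $4001$ there. If $u$ precedes $v$, then
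$$
|z_u-2000\alpha_v|\le\alpha_v\sqrt{2000^2+26^2}\le2000.25\,\alpha_v .
$$
By Cauchy's estimate, some $q=O(\log P)$ makes the Taylor error at every such $z_u$ at most $\delta/2$.

For opposite ordinary lines with $u$ preceding $v$, define
$$
\eta_{uv}=\exp\bigl(\Lambda_{v,\theta_v}(z_u)-\Lambda(z_u+z_v)\bigr)-1
$$
if both phases are good, and $\eta_{uv}=0$ otherwise. Then $|\eta_{uv}|\le\delta$.

**Step 3: controlling the corrections.** The sum (9) can involve exponential cancellation, so these pointwise bounds do not suffice by themselves. Let $\chi_v$ be the indicator that $\theta_v$ is bad, and define the polynomial
$$
I(s)=\sum_{(\theta_v)}\ \prod_v\mu_v(\theta_v)\prod_{ij}K_{ij}(\theta_i+\theta_j)
\prod_{v\text{ ordinary}}(1-s\chi_v)\prod_{uv\text{ ordinary}}(1+s\eta_{uv}).
$$
The sum includes the anchor phases. The last two products have at most $P^2$ factors in total, which we call *correction factors*. The desired value is $I(0)$. We claim that
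$$
|I(s)|\le3(2P)^{2L}A\qquad\text{for }|s|\le2P.\tag{12}
$$

Expand the correction factors, and consider a term in which $k$ of them contribute their nonconstant part. Let $U$ consist of the anchors and the lines occurring in these $k$ factors. Then $|U|\le2L+2k$. Fix the phases on $U$.

The selected parts depend only on these phases. By (10), their product with all the $K_{ij}$ having $i,j\in U$ has modulus at most $(|s|\delta)^k$. Here distinct bad lines use disjoint sets of cells in (10).

Sum the remaining kernels, with the coefficients $\mu_v$ for $v\notin U$, over the phases outside $U$. The result is exactly
$$
\mathbb E\Bigl[\prod_{v\notin U}f_v(S_v)\prod_{v\in U}\mathbf e(\theta_vS_v')\Bigr],
$$
where $S'_v$ is the sum of those entries of line $v$ whose other line is outside $U$. Its modulus is at most $\mathbb E\prod_{v\notin U}|f_v(S_v)|\le P^{|U|}A$.

Summing over the phases on $U$ costs a further factor $2^{|U|}$. Altogether,
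$$
|I(s)|\le(2P)^{2L}A\,(1+4P^2|s|\delta)^{P^2},
$$
which proves (12).

Write $I(s)=\sum_kI_k(s-1)^k$. Cauchy's estimate on the circle $|s-1|=P$ gives $|I_k|\le3(2P)^{2L}AP^{-k}$. Hence
$$
\Bigl|I(0)-\sum_{k\le k_0}(-1)^kI_k\Bigr|\le\frac{\tau A}2\qquad\text{for some }k_0=O\Bigl(L+\frac{\log(1/\tau)}{\log P}\Bigr).
$$

**Step 4: computing the coefficients.** To obtain $I_k$, choose $k$ correction factors, differentiate them, and evaluate the others at $s=1$. Enumerate these choices for $k\le k_0$, together with the phases of the anchors and of the lines in the chosen factors. The number of cases is
$$
P^{O(L+k_0)}=P^{O(\log P)}\tau^{-O(1)}\le2^{O(P)}.
$$

Fix a case, and list the remaining lines in order as $v_1,\dots,v_t$. Only their good phases contribute. By (11), the contribution is an explicit constant of modulus at most $2^{O(P)}$ times
$$
\sum_{\theta_1,\dots,\theta_t\text{ good}}\ \prod_{l=1}^tw_l(\theta_l)\,e^{\ell_l},\qquad
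\ell_l=\sum_u\bigl(\Lambda_{v_l,\theta_l}(z_u)-\Lambda(\gamma_{uv_l})\bigr).\tag{13}
$$
Here $u$ ranges over the lines among $v_1,\dots,v_{l-1}$ opposite to $v_l$. The weight $w_l$ absorbs $\mu_{v_l}$ and all factors joining $v_l$ to the fixed lines. Thus $\sum_\theta|w_l(\theta)|\le6$ and $|\ell_l|\le27P$.

Replace each exponential in (13) by its Taylor polynomial $\exp_d$ of degree $d=CP^2$. The total error over all cases is at most $2^{O(P^2)-d}$. For large $C$ this is below $\tau A/4$.

Let $y\in\mathbb C^{2q}$ list the power sums $\sum z_u^k$, $1\le k\le q$, over $u\in\{v_1,\dots,v_{l-1}\}$, separately for rows and columns. For fixed $\theta_l=\theta$, the exponent $\ell_l$ is an affine function $\ell_{l,\theta}(y)$. Processing $v_l$ adds a known vector $y_{l,\theta}$ to $y$. So the truncated sum equals $G_1(0)$, where
$$
G_{t+1}=1,\qquad G_l(y)=\sum_{\theta\text{ good}}w_l(\theta)\exp_d\bigl(\ell_{l,\theta}(y)\bigr)\,G_{l+1}(y+y_{l,\theta}).
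$$
Each $G_l$ is a polynomial of degree $O(P^3)$ in $O(\log P)$ variables. It has $P^{O(\log P)}$ coefficients, and the recursion takes $P^{O(\log P)}$ arithmetic operations.

Finally, consider precision. The scalar data are elementary functions of rational inputs and can be approximated in polynomial time. Each of the at most $2P$ rounds is a linear map on coefficient vectors, of norm at most $2^{\operatorname{poly}(P,\mathcal L)}$. Since $\tau A\ge2^{-P}P^{-2P}$, a working precision of $\operatorname{poly}(P,\mathcal L)$ bits keeps the total rounding error below $\tau A/4$. ∎

## 5. Proof of Theorem 1

If $\varepsilon<2^{-N}$, count exactly by dynamic programming over the cells. The state consists of the partial row sums and the partial sum of the current column. This takes time $2^NN^{O(1)}=\varepsilon^{-O(1)}$.

So assume $\varepsilon\ge2^{-N}$. Round $M$ up to an integer, and increase it if necessary to a large absolute constant. Then $m,n\le M$ and $\varepsilon\ge2^{-M}$. Moreover, $M\ge N$ or $M\ge1/\varepsilon$.

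Let $b=(r,c)$ be the input. Arrange that row 1 and column 1 have the largest sums, so $r_1,c_1\ge N/M$. Denote row 1 by $o$. A margin vector is determined by its coordinates other than $o$.

### 5.1. The weights

Set $Q=M^4$, $h=M^{26}$ and $P=M^{27}$. Write $x_v(s)=(s-b_v)/b_v$. Put $f_o=g_o=1$, and for $v\ne o$ define
$$
f_v(s)=\cos^{2h}\frac{\pi x_v(s)}Q=4^{-h}\sum_{|k|\le h}\binom{2h}{h+k}\mathbf e\Bigl(\frac{k(s-b_v)}{Qb_v}\Bigr),\qquad g_v=f_v+\frac1P .
$$
Both families satisfy the hypotheses of Theorem 10.

The *window* of $v$ is the set of integers $s$ with $|x_v(s)|\le M^{-7}$. Since $\cos y\le e^{-y^2/2}$ for $|y|\le\pi/2$,
$$
f_v(s)\le e^{-M^4}\qquad\text{if }M^{-7}<|x_v(s)|\le Q/2.\tag{14}
$$

The sum of $f_v$ over one period is the efficiently computable rational number
$$
w_v=Qb_v4^{-h}\sum_{|k|\le h,\ Qb_v\mid k}\binom{2h}{h+k}\ \ge\ \frac{Qb_v}{2h+1}\ \ge\ M^{-23}b_v.\tag{15}
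$$
By (14) and (15), the sum of $f_v$ over its window lies between $(1-Pe^{-M^4})w_v$ and $w_v$. Put $Z_*=Z(b)\prod_{v\ne o}w_v$. It suffices to approximate $Z_*$.

For $u\in\mathbb R_{>0}^V$ and $\varphi\in\{f,g\}$, define a sum over all integer margin vectors $b'$:
$$
W_\varphi(u)=\sum_{b'}Z(b')\prod_v\varphi_v(b'_v)\,e^{-u_vx_v},\qquad x_v=x_v(b'_v).
$$
In the model of Section 4 with $\alpha_v=u_v/b_v$,
$$
W_\varphi(u)=e^{\sum_vu_v}\prod_{ij}(1-e^{-\gamma_{ij}})^{-1}\ \mathbb E\prod_v\varphi_v(S_v).\tag{16}
$$
So Theorem 10 computes both $W_f(u)$ and $W_g(u)$ within additive error $\tau W_g(u)$.

Let $\mathcal B=[1,M^2+1]^V$ and $\mathcal B^+=[1/2,M^2+1]^V$. The function $F=\log W_g$ is convex, and
$$
\max_{\mathcal B^+}F-\min_{\mathcal B^+}F=O(M^3).\tag{17}
$$
Indeed, in (16) we have $\sum u_v=O(M^3)$. Each $1-e^{-\gamma_{ij}}$ varies by a factor $O(M^2)$. The expectation for $g$ lies between $P^{-2M}$ and $2^{2M}$.

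### 5.2. A good tilt exists

**Lemma 11.** $\min_{\mathcal B}W_g\le M^{O(\log M)}Z_*$.

*Proof.* Take $a$ from Lemma 9 and set $u_v=1+a_vb_v$. Then $u\in\mathcal B$. Let $k=\lfloor N/M^3\rfloor$. Since $r_1,c_1\ge N/M$ and $a\cdot b\le M^2$, we have $k\,a\cdot e_{11}\le1$.

Let $b'$ have total $N'$. Use $Z(b')\le Z(b'+ke_{11})$, then Theorem 6 at $b'+ke_{11}$ and at $b$, and Lemma 9. Since $\kappa$ decreases, we get
$$
Z(b')\le M^{O(\log M)}Z(b)\,e^{a\cdot(b'-b)}\,\frac{\kappa(k)}{\kappa(N'+k)}\prod_{v\ne o}\frac{\kappa(b'_v)}{\kappa(b_v)}.
$$
Write $x^+=\max(x,0)$. Summing the column margins gives $N'/N\le1+\sum_{v\ne o}x_v^+$. Hence
$$
\frac{\kappa(k)}{\kappa(N'+k)}\le CM^{3/2}\sqrt{1+N'/N}\le CM^{3/2}\prod_{v\ne o}e^{x_v^+/2}.
$$
Also $\sum_vu_vx_v=a\cdot(b'-b)+\sum_vx_v$ and $x_o\ge-1$. Therefore
$$
W_g(u)\le M^{O(\log M)}Z(b)\prod_{v\ne o}\sum_{s\ge0}g_v(s)\psi_v(s),\qquad
\psi_v(s)=\frac{\kappa(s)}{\kappa(b_v)}\,e^{-x_v(s)+x_v(s)^+/2}.
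$$

On the window, $\psi_v=1+O(M^{-7})$. Everywhere, $\psi_v(s)\le C\sqrt{b_v/(s+1)}\,e^{-s/(2b_v)}$. Thus $\sum_s\psi_v(s)=O(b_v)$, and the terms with $x_v(s)>Q/2$ sum to $O(b_ve^{-Q/4})$. By (14) and (15),
$$
\sum_sg_v(s)\psi_v(s)\le(1+O(M^{-7}))w_v+O(b_v/P)\le(1+O(M^{-4}))w_v .
$$
Multiplying over the at most $2M$ lines proves the lemma. ∎

### 5.3. Every tilt in the box gives the right count

**Lemma 12.** For every $u\in\mathcal B$, $|W_f(u)-Z_*|\le\varepsilon Z_*/2$.

*Proof.* First consider the vectors $b'$ for which every coordinate $v\ne o$ lies in its window. If $M\ge N$, the only such vector is $b$.

Otherwise $M\ge1/\varepsilon$. Each choice of window values determines one positive margin vector $b'$, and
$$
b'-b=\sum_{i\ge2}(r_i'-r_i)e_{i1}+\sum_{j\ge2}(c_j'-c_j)e_{1j}+te_{11},\qquad|t|\le2NM^{-7}.
$$
Move from $b$ to $b'$ by unit steps in these directions. All intermediate margins are at least $b/2$.

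By Lemma 5, a step along $e_{i1}$, $e_{1j}$ or $e_{11}$ changes $\log Z$ by $O(M^4/r_i)$, $O(M^4/c_j)$ or $O(M^4/N)$, respectively. These quantities are small whenever such a step occurs. Summing over the steps gives $Z(b')=(1+O(M^{-2}))Z(b)$. Also $\sum_vu_vx_v=O(M^{-4})$.

In both cases, these vectors contribute between $(1-\varepsilon/4)Z_*$ and $(1+\varepsilon/4)Z_*$.

Now suppose some $b'_v$ with $v\ne o$ is outside its window. If $x_v\le Q/2$, then $f_v\le Pe^{-M^4}g_v$ by (14). If $x_v>Q/2$, then $f_v\le e^{-Q/4}e^{x_v/2}g_v$, and the factor $e^{x_v/2}$ amounts to lowering $u_v$ by $1/2$. By (17) and Lemma 11, all these vectors together contribute at most
$$
2M\bigl(Pe^{-M^4}+e^{-M^4/4}\bigr)\max_{\mathcal B^+}W_g\le e^{-M^4/4+O(M^3)}Z_*\le\varepsilon Z_*/4 .\qquad∎
$$

### 5.4. Finding the tilt

For $u\in\mathcal B$, normalize the summands of $W_g(u)$ to a probability distribution. Then $\partial_v^2F(u)=\operatorname{Var}(x_v)$. By (17), $\mathbb Ee^{x_v/2}\le e^{O(M^3)}$. Since $x_v\ge-1$, it follows that $\partial_v^2F=O(M^6)$ on $\mathcal B$.

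Run a local search on the grid of mesh $s=M^{-10}$ in $\mathcal B$, starting from $(1,\dots,1)$. Use Theorem 10 to evaluate $F$ within $s^2/4$ at the current point and its coordinate neighbours. Move to a neighbour whenever the computed value drops by more than $s^2$.

Each move lowers $F$ by at least $s^2/2$. By (17), the search stops after $M^{O(1)}$ moves.

At the final point $u$, every neighbour has value at least $F(u)-3s^2/2$. By the second derivative bound, the derivative of $F$ in each feasible coordinate direction is at least $-O(M^6s)$. The box has $\ell_1$-diameter at most $2M^3$, so convexity gives
$$
F(u)\le\min_{\mathcal B}F+O(1/M).
$$
By Lemma 11, $W_g(u)\le M^{C\log M}Z_*$.

Now compute $W_f(u)$ by Theorem 10 with $\tau=\varepsilon M^{-C\log M}/4\ge2^{-P}$, and divide by $\prod_{v\ne o}w_v$. By Lemma 12, the result is within relative error $\varepsilon$ of $Z(b)$.

The algorithm makes $M^{O(1)}$ calls to Theorem 10. Each has $P=M^{27}$, input length $M^{O(1)}\log N$, and $1/\tau\le M^{O(\log M)}/\varepsilon$. This proves Theorem 1. ∎

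## 6. Proof of Corollary 2

Let $\operatorname{vol}(b)$ be the volume of $\mathcal P(b)$ in the $d=(m-1)(n-1)$ free coordinates $y_{ij}$, $i,j\ge2$. It differs from the Euclidean volume by an explicit factor depending only on $m,n$. It is monotone in $b$ and homogeneous of degree $d$.

Let $b_0$ be the margin vector of the matrix with all entries equal to $mn$. After adding this matrix to a nonnegative matrix, we can change each free coordinate by less than one and restore the margins without creating negative entries. Attaching unit cubes to tables gives $Z(b)\le\operatorname{vol}(b+b_0)$. Rounding the free coordinates down gives $\operatorname{vol}(b)\le Z(b+b_0)$.

Since $b_0\le k_0b$ for $k_0=mn(m+n)$, every integer $k\ge k_0$ satisfies
$$
(k-k_0)^d\operatorname{vol}(b)\le Z(kb)\le(k+k_0)^d\operatorname{vol}(b).
$$
Take $k=\lceil10k_0mn/\varepsilon\rceil$, apply Theorem 1 to $kb$ with error $\varepsilon/2$, and divide by $k^d$. ∎
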